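\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda_{\bc}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title[Nonary cubic forms over number fields]
{The Hasse Principle for Nonary Cubic Forms over Number Fields}
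\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle, weak approximation and the Manin--Peyre
conjecture for non-singular cubic forms in at least nine variables over
an arbitrary number field.
\end{abstract}

\maketitle

\section{Introduction}

In 1983 Heath-Brown \cite{HB83} proved that a non-singular cubic form
over $\QQ$ in $n\ge 10$ variables has a non-trivial rational zero.
Hooley \cite{H1} then established the Hasse principle for $n=9$, a case
to which he returned in \cite{H2} and \cite{H3}. His treatment \cite{H8}
of $n=8$ assumes a Riemann Hypothesis for certain Hasse--Weil
$L$-functions. Recently Bonolis, Browning, Glas and Wang \cite{BBGW}
have removed the hypothesis of non-singularity from Heath-Brown's
theorem.

Less is known over a general number field $K$. Pleasants \cite{Pl}
showed that 16 variables suffice for any cubic form. For non-singular
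forms this was reduced to 13 by Skinner \cite{Sk1}, and to 10 by
Browning and Vishe \cite{BV}. In all these ranges there are zeros over
every completion of $K$, by work of Lewis \cite{Le}, whereas a
non-singular form in nine variables may fail to be locally soluble.
Colliot-Th\'el\`ene \cite[Appendix A]{PV} conjectures that the Hasse
principle holds for non-singular cubic forms as soon as $n\ge 5$. Our
purpose is to prove this for $n=9$.

\begin{theorem}\label{th1}
Let $K$ be a number field and let $X\subset\PP^{n-1}$ be a non-singular
cubic hypersurface over $K$, with $n\ge 9$. Then $X(K)$ is dense in
$\prod_v X(K_v)$. In particular, if $X$ has a point over every
completion of $K$ then it has a point over $K$.
\end{theorem}

We shall prove this by counting points, for which we need some notation.
Let $C$ be a cubic form defining $X$. Fix a finite set $S$ of places,
containing the infinite places and those dividing $6\,\mathrm{disc}(K)$.
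We take $S$ so large that the ring $\fo$ of $S$-integers is a principal
ideal domain, and that $C$ has coefficients in $\fo$ and is non-singular
modulo every prime $p$ of $\fo$. Put $K_S=\prod_{v\in S}K_v$. Let
$|\cdot|_v$ be the module of $K_v$, and write
$|t|=\prod_{v\in S}|t|_v$ for $t\in K_S$, so that $|b|=\#(\fo/b)$ for
non-zero $b\in\fo$. (For complex numbers the bars have their usual
meaning.) The standard character of the ad\`eles restricts to a
character $\psi$ of $K_S$, with respect to which $\fo$ is a self-dual
lattice. We use the self-dual Haar measure on each $K_v$, so that $\fo$
has covolume 1.

An anticanonical height on $X(K)$ takes the shape
$H(x)=\prod_v\|\bx\|_v^{n-3}$. Here $\|\cdot\|_v$ is a positive
continuous function on $K_v^n\setminus\{\bo\}$ with
$\|t\bx\|_v=|t|_v\|\bx\|_v$, and, after enlarging $S$, we have
$\|\bx\|_v=\max_i|x_i|_v$ for $v\notin S$. Let $\omega_v$ be the
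associated measure on $X(K_v)$, given on a typical chart $x_1=1$ by
\[d\omega_v=\frac{dx_3\cdots dx_n}
{\|\bx\|_v^{n-3}\,|\partial C/\partial x_2|_v}.\]
We write $\omega_S$ for the product measure on
$X_S=\prod_{v\in S}X(K_v)$, and $\kappa$ for the residue at $s=1$ of the
zeta function $\zeta_{\fo}(s)$ of $\fo$.

\begin{theorem}\label{th2}
Let $n\ge 9$, and let $f$ be a continuous function on $X_S$. Then
\[\lim_{Z\to\infty}\frac1Z\sum_{\substack{x\in X(K)\\ H(x)\le Z}}f(x)
=\frac{\kappa}{n-3}\int_{X_S}f\,d\omega_S\;
\prod_p\left(1-\frac1{|p|}\right)\frac{\#X(\fo/p)}{|p|^{n-2}}.\]
\end{theorem}

The product converges absolutely, and its factors are positive by the
Chevalley--Warning theorem. Since $\omega_S$ has full support and $S$
may be taken as large as we please, Theorem \ref{th1} follows at once.
The case $f=1$ is Manin's conjecture for $X$, with the constant
predicted by Peyre \cite{Pe}. Over a general number field we know of
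such a formula only for $n\ge 17$, where it was deduced by Loughran
\cite{Lo} from work of Skinner \cite{Sk2}; see also Frei and Madritsch
\cite{FM}.

Theorem \ref{th2} comes from a smoothed count. By a \emph{weight} on
$K_S^m$ we mean a function of compact support which is infinitely
differentiable at the infinite places and locally constant at the finite
ones. Let $\Omega=\prod_{v\in S}(K_v^n\setminus\{\bo\})$, and let $\mu$
be the Leray measure $d\bx/dC$ on
$\mathcal X=\{\bx\in\Omega:\,C(\bx)=0\}$.

\begin{theorem}\label{th3}
Let $n\ge 9$ and let $w$ be a weight supported in $\Omega$. Then
\[\sum_{\substack{\bx\in\fo^n\\ C(\bx)=0}}w(\bx/P)
=\fS\mu(w)|P|^{n-3}+O\left(|P|^{n-3}(\log|P|)^{-5/54}\right)\]
uniformly for $P\in K_S^*$ with $|P|\ge 2$, where
\[\fS=\zeta_{\fo}(n-3)
\prod_p\left(1-\frac1{|p|}\right)\frac{\#X(\fo/p)}{|p|^{n-2}}.\]
When $n\ge 10$ the error term may be replaced by $O(|P|^{n-3-1/400})$.
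\end{theorem}

The circle method leads to the sums
\[S_b(\bc)=\sumstar_{a\bmod b}\ \sum_{\bx\bmod b}
\psi\left(\frac{aC(\bx)+\bc\cdot\bx}{b}\right),\qquad
\la(b)=\frac{|S_b(\bc)|}{|b|^{(n+1)/2}},\]
where the star restricts $a$ to be coprime to $b$. In the critical range
$b$ has size $|P|^{3/2}$ and $\bc\in\fo^n$ has size $|P|^{1/2}$. If
$\la(b)$ were of order 1, the non-zero vectors $\bc$ would produce an
error of $|P|^{(9-n)/4}$ times the main term. For $n=9$ we must
therefore show that $\la(b)$ tends to zero on average.

The dual variety of $X$ is defined by an absolutely irreducible form $G$
of degree $3\cdot2^{n-2}$, which we take to have coprime coefficients in
$\fo$. We write $b_{\bc}$ for the largest divisor of $b$ composed of
primes dividing $G(\bc)$. By a \emph{box of side} $L\in K_S^*$ we mean a
set $\bz+L\cK$, where $\cK\subset K_S^m$ is a fixed compact set and
$\bz\in K_S^m$ is arbitrary. The estimate we need is then as follows.

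\begin{theorem}\label{th4}
Let $n=9$ and $B\ge 2$. If $\mathcal B\subset K_S^9$ is a box of side
$L$, with $|L|\ge B^{1/10}$, then
\[\sum_{\bc\in\fo^9\cap\mathcal B}\
\sum_{\substack{|b|\le B\\ |b_{\bc}|\le B^{1/20}}}\la(b)
\ll |L|^9B(\log B)^{-5/54}.\]
\end{theorem}

No cancellation between different moduli is involved here. The mean
square of $\la(p)$ over $\bc$ is close to 1, but since $\la(p)$
fluctuates its mean is smaller, and multiplicativity turns this into a
saving of a power of $\log B$. In the theory of cubic forms this
observation is due to Hooley \cite{H1}, who drew on a theorem of Katz
\cite{Ka}. The same principle has been applied to Hecke eigenvalues by
Elliott, Moreno and Shahidi \cite{EMS} and Holowinsky \cite{Ho}, and to
Gr\"ossencharacters by Heath-Brown \cite{HB22}. Like these authors we
obtain an explicit exponent from a polynomial majorant for the absolute
value.

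With so small a saving we cannot afford to lose even one logarithm to
the unit group. The $\delta$-symbol of Browning and Vishe \cite{BV}
depends only on norms. We use instead a form of the $\delta$-symbol of
\cite{DFI} and \cite{HB96} in which the divisors are elements rather
than ideals, as in Getz \cite{Ge} and Molla \cite{Mo}, and in Lemma
\ref{ldelta} we bound its Fourier transform without any loss. A second
difficulty lies in the oscillatory integrals. Hooley works near a real
point at which the Hessian does not vanish. We shall instead treat the
places of $S$ together with the cube-full part of the modulus, in Lemma
\ref{lA}. It is this that allows an arbitrary weight in Theorem
\ref{th3}.

Sums over moduli, such as $b$ and $p$, run over one generator of each
ideal concerned. The letters $\ep$ and $A$ denote positive constants,
arbitrarily small and arbitrarily large respectively, and $\cK$ denotes
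a fixed compact set. None of these need be the same at each occurrence.
Implied constants may depend on them, on $K$, $S$ and $C$, and on the
fixed weights.

\section{Proof of Theorem \ref{th4}}

We allow any $n\ge 9$ until Lemma \ref{lkatz}, and begin with a remark
on boxes. By the unit theorem there is a compact set
$\mathcal T\subset K_S^*$ such that
\begin{equation}\label{units}
\{t\in K_S^*:\,1\le|t|\le2\}\subseteq\fo^*\mathcal T.
\end{equation}
Up to a unit and a factor from $\mathcal T$, any $L\in K_S^*$ is
therefore equal to $|L|^{1/[K:\QQ]}$ at the infinite places and to 1 at
the finite places. Hence there is a $t\in K^*$ for which
\begin{equation}\label{box}
t(\fo^m\cap L\cK)\subseteq\{\by\in\mathcal O_K^m:\,
\text{all conjugates of the $y_i$ are }O(|L|^{1/[K:\QQ]})\}.
\end{equation}
On taking differences we see that a box of side $L$ contains
$O(1+|L/b|^m)$ points of $\fo^m$ from any residue class modulo $b$.

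Since $C$ is homogeneous we have $S_b(k\bc)=S_b(\bc)$ whenever $k$ is
coprime to $b$. It follows that $S_b(\bc)$ depends only on the ideal
$b\fo$ and on $\bc$ modulo $b$, and the Chinese Remainder Theorem shows
that it is multiplicative in $b$.

Let $M(\bx)$ be the Hessian matrix of $C$, so that
$M(\bx)\by=M(\by)\bx$ and $M(\bx)\bx=2\nabla C(\bx)$. Over $K$, or over
any of the fields $\fo/p$, the cone $M(\bx)\by=\bo$ in $\mathbb A^{2n}$
meets the diagonal only at the origin. It therefore has dimension at
most $n$, whence
\begin{equation}\label{rank}
\dim\{\bx:\,\mathrm{rank}\,M(\bx)\le\rho\}\le\rho\qquad(0\le\rho\le n).
\end{equation}
If we put $\nu_d(\bx)=\#\{\by\bmod d:\,d\mid M(\bx)\by\}$ it also
follows that
\begin{equation}\label{nu}
\sum_{\bx\bmod d}\nu_d(\bx)\ll|d|^{n+\ep}
\end{equation}
for square-free $d$, and that the $\ep$ may be omitted when $d$ is
prime.

Next let $q=|p|$, and write
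$\sigma_k=q^{-k(n-1)}\#\{\bx\bmod p^k:\,p^k\mid C(\bx)\}$. For $k\ge1$
Hensel's lemma shows that the vectors not divisible by $p$ contribute
$\sigma^*=(q-1)q^{1-n}\#X(\fo/p)$. Thus $\sigma_0=1$ and
\begin{equation}\label{sigma}
\sigma_k=\sigma^*+q^{k-n}\quad(k=1,2),\qquad
\sigma_k=\sigma^*+q^{3-n}\sigma_{k-3}\quad(k\ge3).
\end{equation}
In particular $\sigma_k\ll1$. Our first two lemmas follow the treatment
of the rational case in \cite{HB83} and \cite{H1}.

\begin{lemma}\label{lfull}
Let $b=r^2d$ be square-full, with $d$ square-free, so that $d\mid r$.
Then
\begin{equation}\label{full}
\la(b)\le|d|^{1/2}\sumstar_{a\bmod r}\
\sum_{\substack{\bx\bmod r,\ r\mid C(\bx)\\ r\mid a\nabla C(\bx)+\bc}}
\nu_d(\bx)^{1/2}.
\end{equation}
If $\mathcal C\subset\fo^n$ has at most $N$ elements in each class
modulo $r$, then
\begin{equation}\label{fullav}
\sum_{\bc\in\mathcal C}\la(b)\ll|d||r|^{n+\ep}N.
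\end{equation}
\end{lemma}

To prove (\ref{full}) we replace $a$ by $a+rda'$ in $S_b(\bc)$ and
average over $a'$, which restricts the sum to $r\mid C(\bx)$. We then
replace $\bx$ by $\bx+r\by$, with $\bx$ running modulo $r$ and $\by$
modulo $rd$. Since $b\mid r^3$ the sum over $\by$ is, apart from a
factor of modulus 1,
\[\sum_{\by\bmod rd}\psi\left(\frac{\by\cdot(a\nabla C(\bx)+\bc)}{rd}
+\frac{a\by^TM(\bx)\by}{2d}\right).\]
Translating $\by$ by multiples of $d$ shows that this vanishes unless
$r\mid a\nabla C(\bx)+\bc$. In that case it is $|r|^n$ times a quadratic
Gauss sum modulo $d$, and so has modulus at most
$|b|^{n/2}\nu_d(\bx)^{1/2}$. Each $a$ modulo $r$ has
$|rd|=|bd|^{1/2}$ lifts modulo $b$, and (\ref{full}) follows.

For (\ref{fullav}) it now suffices to show that
\[\sum_{\bx\bmod r,\ r\mid C(\bx)}\nu_d(\bx)^{1/2}
\ll|r|^{n-1+\ep}|d|^{1/2},\]
and by multiplicativity it is enough to prove this, without the $\ep$,
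for $r=p^k$. When $d=1$ we use $\sigma_k\ll1$. When $d=p$ the vectors
not divisible by $p$ contribute $O(q^{(k-1)(n-1)}q^{n-1/2})$, by
Hensel's lemma, Cauchy's inequality and (\ref{nu}). The others
contribute $O(q^{k(n-1)+3-n}q^{n/2})$, by (\ref{sigma}). Both bounds are
satisfactory.

\begin{lemma}\label{lprime}
We have $\la(p)\ll|p|^{1/2}$ and $\la(p^2)\ll|p|$. If $p\nmid G(\bc)$
then $\la(p)\ll1$, and $\la(p^k)=0$ for all $k\ge2$.
\end{lemma}

The first bound comes from applying Deligne's estimate
\cite[Th\'eor\`eme 8.4]{D1} to the sum over $\bx$, for each $a$. The
second follows from (\ref{full}), since the fibres of $\nabla C$ modulo
$p$ are finite, and so have at most $2^n$ points. Suppose now that
$p\nmid G(\bc)$. By Gauss's lemma $C$ divides $G(\nabla C)$ in
$\fo[\bx]$, so that there is no zero $\bx$ of $C$ over
$\overline{\FF}_q$ for which $\bc$ is a multiple of $\nabla C(\bx)$.
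Hence (\ref{full}) gives $\la(p^k)=0$ for $k\ge2$. Moreover the section
$X_{\bc}$ of $X$ by $\bc\cdot\bx=0$ is non-singular modulo $p$. Summing
over $a$, and then along lines through the origin, we find that
\[S_p(\bc)=q\left(1+q\#X_{\bc}(\FF_q)-\#X(\FF_q)\right).\]
By \cite[Th\'eor\`eme 8.1]{D1} we then have
\begin{equation}\label{gamma}
\la(p)=|\gamma(\bc)|+O(q^{-1/2}),\qquad
\gamma(\bc)=\frac{\#X_{\bc}(\FF_q)-\#\PP^{n-3}(\FF_q)}{q^{(n-3)/2}}\ll1,
\end{equation}
and the lemma is proved.

We write $\overline\lambda(b)$ for the mean of $\la(b)$ over $\bc$
modulo $b$. This is a multiplicative function. The next lemma is an
explicit version of the estimate of Katz \cite{Ka} used by Hooley.

\begin{lemma}\label{lkatz}
If $n=9$ then $\overline\lambda(p)\le\frac{49}{54}+O(|p|^{-1/2})$.
\end{lemma}

The $O(q^8)$ vectors with $p\mid G(\bc)$ contribute $O(q^{-1/2})$ to the
mean. To handle the rest, let $\mathcal U\subset\mathbb A^9_{\fo}$ be
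the open set $G\ne0$, with structure map
$\pi:\mathcal U\to\mathrm{Spec}\,\fo$. The $X_{\bc}$ form a smooth
proper family of cubic sixfolds over $\mathcal U$. Their primitive
cohomology groups $H^6_{\mathrm{prim}}(\overline X_{\bc},\QQ_2(3))$ form
a lisse sheaf $\mathcal F$ of rank 86, which is pure of weight zero and
carries a perfect symmetric pairing with values in $\QQ_2$. The trace of
Frobenius at $\bc\in\mathcal U(\FF_q)$ is $\gamma(\bc)$.

Over $\mathbb C$ the fibre of $\mathcal F$ is the vanishing cohomology
of a hyperplane section of $X$. According to Deligne
\cite[Corollaire 5.5]{D1}, \cite[Th\'eor\`eme 4.4.1]{D2}, the monodromy
group of a Lefschetz pencil acts absolutely irreducibly on this space,
and is either finite or Zariski dense in the orthogonal group. A finite
group would preserve a definite form on the real vanishing cohomology,
and by Schur's lemma this would be proportional to the intersection
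form. However the primitive Hodge numbers of a cubic sixfold are
$h^{4,2}=h^{2,4}=8$ and $h^{3,3}=70$, so the intersection form is
indefinite. The geometric monodromy group of $\mathcal F$ on
$\mathcal U_{\overline K}$ is therefore $O(86)$.

For $k=0,1,2,3$ the invariants of $O(86)$ in the $2k$-th tensor power of
its standard representation have dimension $m_k=1,1,3,15$ respectively.
Since $\pi_1(\mathcal U)$ acts through $O(86)$ we may write
$\mathcal F^{\otimes2k}=\QQ_2^{m_k}\oplus\mathcal G_k$, where
$\mathcal G_k$ has no coinvariants on $\mathcal U_{\overline K}$. Thus
$H^{18}_c(\mathcal U_{\overline K},\mathcal G_k)=0$. The sheaves
$R^i\pi_!\mathcal G_k$ are constructible, so that their stalks have
bounded dimension, and $R^{18}\pi_!\mathcal G_k$ vanishes at all but
finitely many primes. By \cite[Th\'eor\`eme 3.3.1]{D2} the eigenvalues
of Frobenius on $H^i_c$ have modulus at most $q^{i/2}$. The trace
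formula therefore gives
\[\sum_{\bc\in\mathcal U(\FF_q)}\gamma(\bc)^{2k}=m_kq^9+O(q^{17/2})
\qquad(0\le k\le3).\]
Finally, the identity
\[y^6-12y^4+75y^2-108y+44=(y-1)^2(y-2)^2(y^2+6y+11)\]
shows that $108|\gamma|\le\gamma^6-12\gamma^4+75\gamma^2+44$ for all
real $\gamma$. Since $(15-36+75+44)/108=49/54$, the lemma follows from
(\ref{gamma}).

We also need a standard upper bound for multiplicative functions, in
the spirit of Hall and Tenenbaum \cite[Chapter 0]{HT}.

\begin{lemma}\label{lmult}
Let $f$ be a multiplicative function on the ideals of $\fo$, supported
on square-free ideals, with $0\le f(p)\le A$. Then for $y>1$ we have
\[\sum_{|l|\le y}f(l)\ll_A\frac{y}{\log y}
\sum_{|l|\le y^{1/20}}\frac{f(l)}{|l|}.\]
\end{lemma}

Indeed, writing $\log y=\log|l|+\log(y/|l|)$ we have
\[(\log y)\sum_{|l|\le y}f(l)\le\sum_{|l|\le y}f(l)
\left(A\sum_{|p|\le y/|l|}\log|p|+\frac{y}{|l|}\right)
\ll y\sum_{|l|\le y}\frac{f(l)}{|l|}.\]
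For any fixed $\eta>0$ the last sum is $O_{\eta}(\Pi)$, where
$\Pi=\prod_{|p|\le y^{\eta}}(1+f(p)/|p|)$. If we expand $\Pi$ as a sum
of terms $f(l)/|l|$, and weight each by $\log|l|$, the total is at most
\[\Pi\sum_{|p|\le y^{\eta}}\frac{A\log|p|}{|p|}\ll\eta\Pi\log y.\]
For small enough $\eta$ the terms with $|l|>y^{1/20}$ therefore account
for at most half of $\Pi$, which proves the lemma.

We can now prove Theorem \ref{th4}. Let $f_{\bc}(l)=\la(l)$ when $l$ is
coprime to $G(\bc)$, and $f_{\bc}(l)=0$ otherwise. By Lemma \ref{lprime}
this satisfies the conditions of Lemma \ref{lmult}, uniformly in $\bc$.
We write $b=b_{\bc}l$, and sum over $l$ with
$y=B/|b_{\bc}|\ge B^{19/20}$. On recombining the two factors we obtain
\[\sum_{\substack{|b|\le B\\ |b_{\bc}|\le B^{1/20}}}\la(b)
\ll\frac{B}{\log B}\sum_{|b|\le B^{1/10}}\frac{\la(b)}{|b|}.\]
On the right we have $|b|\le|L|$, so that the sum of $\la(b)$ over
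$\bc\in\mathcal B$ is $O(|L|^9\overline\lambda(b))$. Taking $\mathcal C$
to be a complete set of residues in (\ref{fullav}) we see that
$\overline\lambda(r^2d)\ll|d||r|^{\ep}$ for square-full $r^2d$, whence
$\sum_{k\ge2}\overline\lambda(p^k)|p|^{-k}\ll|p|^{-3/2}$. Lemma
\ref{lkatz} then yields
\[\sum_{|b|\le B}\frac{\overline\lambda(b)}{|b|}\le
\prod_{|p|\le B}\left(1+\frac{49}{54|p|}+O(|p|^{-3/2})\right)
\ll(\log B)^{49/54},\]
and the theorem follows.

\section{Proof of Theorem \ref{th3}: the main term}

For $\bz\in K_S^m$ we put
$\br{\bz}=\prod_{v\in S}\max(1,|z_1|_v,\dots,|z_m|_v)$. This changes by
at most a bounded factor if $\bz$ is translated by an element of a
compact set, or multiplied by an element of a compact subset of $K_S^*$.
Thus if $\cK$ is a compact neighbourhood of the origin and $A>m$ we have
\begin{equation}\label{cover}
\br{\by}^{-A}\ll\int\br{\bz}^{-A}\mathbf 1_{\cK}(\by-\bz)\,d\bz,
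\qquad\int\br{\bz}^{-A}d\bz<\infty.
\end{equation}
Our remark on boxes now gives
$\sum_{\bc\in\fo^m}\br{\bc/L}^{-A}\ll1+|L|^m$. Since
$\br{\bc/L}\ge|L|^{-1}$ for $\bc\ne\bo$ we deduce that
\begin{equation}\label{lattice}
\sum_{\bo\ne\bc\in\fo^m}\br{\bc/L}^{-2A}\ll\min(|L|^m,|L|^A).
\end{equation}
We call a family of weights \emph{bounded} if its members are supported
in a common compact set, are invariant under translation by a common
open subgroup at the finite places, and have uniformly bounded
derivatives of each order. For such a family the Fourier transforms
$\widehat w(\bu)=\int w(\bx)\psi(-\bu\cdot\bx)d\bx$ are uniformly
$O(\br{\bu}^{-A})$.

Fix a set $\mathcal E$ of representatives for the finite group
$K_S^*/K_S^{*2}$. After replacing $w(\bx)$ by $w(\bx/e)$ for some
$e\in\mathcal E$ we may suppose that $P$ is a square. Then $P^3=Q^2$
with $Q\in K_S^*$. We write $T=|P|$, so that $|Q|=T^{3/2}$, and we may
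assume that $T$ is large.

Let $g\ge0$ be a weight on $K_S$, supported in $K_S^*$, with $\int g=1$.
For $\alpha\in\fo$ consider the finite sum
\[\sum_{\substack{0\ne k\in\fo\\ k\mid\alpha}}
\left\{g\left(\frac kQ\right)-g\left(\frac{\alpha}{kQ}\right)\right\},\]
in which $k$ runs over elements. If $\alpha\ne0$ it vanishes, by the
symmetry $k\mapsto\alpha/k$. If $\alpha=0$ it equals $|Q|/c_Q$, where
$c_Q=1+O(|Q|^{-A})$ by Poisson summation and (\ref{lattice}). Detecting
the condition $k\mid\alpha$ by additive characters we obtain
\[\mathbf 1_{\alpha=0}=\frac{c_Q}{|Q|^2}\sum_b\ \sumstar_{a\bmod b}
\psi\left(\frac{a\alpha}{b}\right)h_b\left(\frac{\alpha}{Q^2}\right),\]
where
\[h_b(y)=\sum_{0\ne k\in b\fo}\frac{g(k/Q)-g(yQ/k)}{|k/Q|}.\]
When $y$ is confined to a compact set only finitely many $k$ and $b$
occur. We take $\alpha=C(\bx)$ and apply Poisson summation in each class
modulo $b$. The sum in Theorem \ref{th3} becomes
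\begin{equation}\label{poisson}
c_QT^{n-3}\sum_b|b|^{-n}\sum_{\bc\in\fo^n}S_b(\bc)J_b(P\bc/b),
\end{equation}
with
\[J_b(\bu)=\int w(\bx)h_b(C(\bx))\psi(-\bu\cdot\bx)\,d\bx.\]
All that we need to know about $h_b$ is contained in the following
result.

\begin{lemma}\label{ldelta}
Let $\phi$ be a fixed weight on $K_S$, and let $\Gamma_b$ be the Fourier
transform of $\phi h_b$. Then
\[\Gamma_b(\theta)\ll\left(1+\br{\theta}|b/Q|\right)^{-A}
\quad\text{and}\quad\Gamma_b(0)=\phi(0)+O\left(\min(1,|b/Q|)\right).\]
\end{lemma}

For the proof we put $g_1(z)=g(z)/|z|$, and note that
$\Gamma_b(\theta)=\sum_{0\ne k\in b\fo}\Phi(k/Q)$, where $\Phi$ is the
weight
\[\Phi(z)=\widehat\phi(\theta)g_1(z)
-\int\phi(zt)g(t)\psi(-\theta zt)\,dt.\]
Define $\theta^*\in K_S^*$ by taking $\theta^*_v=\theta_v$ if
$|\theta|_v\ge1$, and $\theta^*_v=1$ otherwise, so that
$|\theta^*|=\br{\theta}$. The functions $t\mapsto\phi(zt)g(t)$ form a
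bounded family, and vanish unless $z$ lies in a compact set. Hence
\[\Phi(z)\ll\br{z}^{-A}\br{\theta z}^{-A}\le\br{\theta^*z}^{-A}.\]
When $\br{\theta}|b/Q|\ge1$ the lemma now follows from (\ref{lattice}).

In the remaining case we have $|b|<|Q|$. We find that
\[\widehat\Phi(\xi)=\widehat\phi(\theta)\widehat g_1(\xi)
-\int g_1(t)\widehat\phi(\theta+\xi/t)\,dt.\]
Thus $\widehat\Phi(0)=0$, while $\Phi(0)=-\phi(0)$, and Poisson
summation yields
\[\Gamma_b(\theta)=\phi(0)+|Q/b|\sum_{0\ne j\in\fo}\widehat\Phi(jQ/b).\]
If $\theta=0$ then $\widehat\Phi(\xi)\ll\br{\xi}^{-A}$, and
(\ref{lattice}) gives the second assertion. For general $\theta$ the
first term of $\widehat\Phi$ contributes $O(1)$ in the same way. In the
second term we substitute $\eta=jQ/(bt)$, which preserves the measure
$dt/|t|$. Its contribution is then at most
\[\int|\widehat\phi(\theta+\eta)|\left\{\frac{|Q|}{|b\eta|}
\sum_{0\ne j\in\fo}g\left(\frac{jQ}{b\eta}\right)\right\}d\eta.\]
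The expression in braces is $O(1)$ by (\ref{lattice}). Hence
$\Gamma_b(\theta)\ll1$, as required.

We can now evaluate the terms with $\bc=\bo$. Since $C$ is a submersion
on $\Omega$, the image of the measure $w(\bx)d\bx$ under $C$ is
$\phi(y)dy$ for a weight $\phi$ with $\phi(0)=\mu(w)$. The lemma
therefore gives $J_b(\bo)=\mu(w)+O(\min(1,|b/Q|))$. With $q=|p|$ we have
\[q^{-kn}S_{p^k}(\bo)=\sigma_k-\sigma_{k-1}\ll q^{-2k}\qquad(k\ge1),\]
by Lemma \ref{lprime} for $k=1$ and by (\ref{sigma}) thereafter. Hence
$|b|^{-n}S_b(\bo)\ll|b|^{-2+\ep}$. Moreover $\sigma_k$ tends to
$\sigma^*/(1-q^{3-n})$, so that $\sum_b|b|^{-n}S_b(\bo)=\fS$. We
conclude that
\begin{equation}\label{main}
\sum_b|b|^{-n}S_b(\bo)J_b(\bo)=\fS\mu(w)+O(|Q|^{-1/2}).
\end{equation}

\section{Proof of Theorem \ref{th3}: the error term}

In view of (\ref{poisson}) and (\ref{main}) it remains to estimate
\[E=\sum_b|b|^{(1-n)/2}\sum_{\bc\ne\bo}\la(b)|J_b(P\bc/b)|.\]
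We now take $\phi$ in Lemma \ref{ldelta} to be equal to 1 on
$C(\mathrm{supp}\,w)$, so that
\[J_b(\bu)=\int\Gamma_b(\theta)I(\theta,\bu)\,d\theta,\qquad
I(\theta,\bu)=\int w(\bx)\psi(\theta C(\bx)-\bu\cdot\bx)\,d\bx.\]
Given $\theta$ we write $\theta^*=e_0\tau^2$ with $e_0\in\mathcal E$.
Then $|\tau|\asymp\br{\theta}^{1/2}$, and $|\tau|_v\gg1$ for each
$v\in S$. For $L\in K_S^*$ we define
\[\Psi_L(\bc)=\sum_{e\in\mathcal E}\int_{\cK}
\br{\bc/L-e\tau\nabla C(\bx)}^{-10n}\,d\bx.\]
The following is a variant of a familiar estimate (compare
\cite[Lemma 9]{BHB}), arranged so that one majorant serves for all the
moduli in a dyadic range.

\begin{lemma}\label{lint}
Let $b_0\in K_S^*$ and $L=\tau b_0/P$. If the fixed set $\cK$ is large
enough then $I(\theta,P\bc/b)\ll\Psi_L(\bc)$ for all
$b\in b_0\mathcal T$.
\end{lemma}

To see this we replace $\bx$ by $\bx+\by/\tau$ in $I(\theta,\bu)$, and
average over $\by$ against a weight $\chi$ with $\int\chi=1$. The
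variable $\bx$ is still confined to a compact set. The terms of degree 2
and 3 in $\by$ in $\theta C(\bx+\by/\tau)$ have bounded coefficients.
When they are absorbed into $\chi(\by)w(\bx+\by/\tau)$ we obtain a
bounded family of weights in $\by$, and so
\[I(\theta,\bu)\ll\int_{\cK}
\br{(\bu-\theta\nabla C(\bx))/\tau}^{-10n}\,d\bx.\]
Here we may replace $\theta$ by $\theta^*$, the difference being
bounded. If $b=b_0t$ and $\bu=P\bc/b$ the integrand is then of order
$\br{\bc/L-te_0\tau\nabla C(\bx)}^{-10n}$. We write $te_0=et_1^2$, with
$e\in\mathcal E$ and $t_1$ in a compact subset of $K_S^*$. Since
$t_1^2\nabla C(\bx)=\nabla C(t_1\bx)$, the lemma follows on changing
variables and enlarging $\cK$.

We note two properties of $\Psi_L$. Since
$\br{\by}\gg\br{\by/\tau}$ we have
\begin{equation}\label{decay}
\Psi_L(\bc)\ll\br{\bc/(L\tau)}^{-10n}.
\end{equation}
Further, (\ref{cover}) shows that for any $f\ge0$ we have
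\begin{equation}\label{transfer}
\sum_{\bc\in\fo^n}f(\bc)\Psi_L(\bc)\ll
\sup_{\mathcal B}\sum_{\bc\in\fo^n\cap\mathcal B}f(\bc),
\end{equation}
where $\mathcal B$ runs over boxes of side $L$.

Our next lemma corresponds, when $K=\QQ$ and $\tau=1$, to Heath-Brown's
average \cite{HB83} for square-full moduli. The new feature is the
saving of a power of $|\tau|$ in the second term.

\begin{lemma}\label{lA}
For square-full $b$ and any $L\in K_S^*$ we have
\[\sum_{\bc\in\fo^n}\la(b)\Psi_L(\bc)\ll
|b|^{1/2+\ep}\left(|L|^n+|b/\tau|^{n/3}\right).\]
\end{lemma}

If $k\in\fo$ is non-zero and coprime to $b$ then
$\lambda_{k\bc}(b)=\la(b)$ and $\Psi_{kL}(k\bc)=\Psi_L(\bc)$, so the sum
does not decrease when $L$ is replaced by $kL$. When $|L|^3<|b/\tau|$
the Prime Ideal Theorem provides a prime $k\nmid b$ with
$|b/\tau|\le|kL|^3\ll|b|^{\ep}|b/\tau|$. We may therefore assume that
\begin{equation}\label{Lbig}
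|L|^3\ge|b/\tau|.
\end{equation}
Choose a weight $w_1\ge\mathbf 1_{\cK}$, and a function
$W\ge\mathbf 1_{\cK}$ whose Fourier transform is a weight. We write
$b=r^2d$ and apply (\ref{cover}) and (\ref{full}), dropping the
condition $r\mid C(\bx)$. Since $|d|^{1/2}|r|=|b|^{1/2}$, it is enough
to show that
\[\Sigma=\sum_{\by\bmod r}\nu_d(\by)^{1/2}\int w_1(\bx)
\sum_{\bc\equiv a\nabla C(\by)\,(\mathrm{mod}\,r)}
W\left(\frac{\bc}{L}-e\tau\nabla C(\bx)-\bz\right)d\bx\]
is $O(|b|^{\ep}|L|^n)$, uniformly for $a$ coprime to $r$,
$e\in\mathcal E$ and $\bz\in K_S^n$. We put $\beta=e\tau L/r$ and
$F_{\bj}(\bx)=\bj\cdot\nabla C(\bx)=\frac12\bx^TM(\bj)\bx$. Poisson
summation in $\bc$ then gives
\[\Sigma\ll|L/r|^n\sum_{\bj\in\fo^n\cap(r/L)\,\mathrm{supp}\,\widehat W}
|\Sigma_1(\bj)\Sigma_2(\bj)|,\]
where
\[\Sigma_1(\bj)=\sum_{\by\bmod r}\nu_d(\by)^{1/2}
\psi\left(\frac{aF_{\bj}(\by)}{r}\right),\qquad
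\Sigma_2(\bj)=\int w_1(\bx)\psi(\beta F_{\bj}(\bx))\,d\bx.\]

Suppose that $M(\bj)$ has rank $\rho$ over $K$, and let $\Delta\in\fo$
be a non-zero minor of order $\rho$, with $\Delta=1$ if $\rho=0$. Put
$s=r/d$. We split $\Sigma_1$ into classes modulo $d$ and use Cauchy's
inequality with (\ref{nu}), obtaining
\[|\Sigma_1(\bj)|^2\ll|d|^{n+\ep}\sum_{\bh\bmod s}
\left|\sum_{\by\bmod r}
\psi\left(\frac{a\{F_{\bj}(\by+d\bh)-F_{\bj}(\by)\}}{r}\right)\right|.\]
The inner sum has modulus $|r|^n$ if $s\mid M(\bj)\bh$, and vanishes
otherwise. Once the $n-\rho$ coordinates of $\bh$ outside the minor are
chosen, there are at most $|\Delta|$ possibilities for the rest. Indeed
the kernel of the corresponding $\rho\times\rho$ matrix modulo $s$ has
the same size as its cokernel, which has order at most $|\Delta|$. Thus
\[|\Sigma_1(\bj)|^2\ll|d|^{n+\ep}|r|^n|s|^{n-\rho}|\Delta|
=|d|^{\ep}|r|^{2n}|s|^{-\rho}|\Delta|.\]
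Similarly, since the functions $\bx\mapsto w_1(\bx+\bh)w_1(\bx)$ form a
bounded family, we have
\[|\Sigma_2(\bj)|^2\ll\int_{\cK}\br{\beta M(\bj)\bh}^{-A}d\bh
\ll|\beta|^{-\rho}|\Delta|^{-1}.\]
For the last step we retain only the rows belonging to the minor, and
make a linear change of variables in the corresponding $\rho$
coordinates of $\bh$. The factors involving $\Delta$ cancel, leaving
\[\Sigma_1(\bj)\Sigma_2(\bj)\ll|b|^{\ep}|r|^n|s\beta|^{-\rho/2}.\]

There are $O(|r/L|^{\rho})$ vectors $\bj$ for each $\rho$. For if
$\rho=0$ then $\bj=\bo$. If there is any non-zero $\bj$ then
$|r/L|\gg1$, so that each coordinate takes $O(|r/L|)$ values, and the
claim follows from (\ref{rank}). Since $r^3/s=b$ we arrive at
\[\Sigma\ll|b|^{\ep}|L|^n\sum_{\rho=0}^n
\left|\frac{b}{\tau L^3}\right|^{\rho/2},\]
and the lemma follows from (\ref{Lbig}).

For vectors on the dual variety we have a second bound.

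\begin{lemma}\label{lB}
For square-full $b=r^2d$, with $d$ square-free, we have
\[\sum_{G(\bc)=0}\la(b)\Psi_L(\bc)\ll
|b|^{\ep}\left(|b|^{n/2}|d|^{-1}+|b||L|^{n-2}\right).\]
\end{lemma}

Here we use a theorem of Paredes and Sasyk \cite[Theorem 1.10]{PS}. Let
$F\in\mathcal O_K[y_1,\dots,y_n]$ have degree at least 5, and suppose
that its leading form is absolutely irreducible. Then for $R\ge1$ the
number of zeros of $F$ in $\mathcal O_K^n$, all conjugates of whose
coordinates have modulus at most $R^{1/[K:\QQ]}$, is $O(R^{n-2})$. The
implied constant depends only on $K$, $n$ and $\deg F$.

Suppose that a box of side $L$ contains $\bc_0\in\fo^n$. The points of
the box congruent to $\bc_0$ modulo $r$ take the form $\bc_0+r\bc'$ with
$\bc'\in\fo^n\cap(L/r)\cK$. We choose $t$ as in (\ref{box}), with $L/r$
in place of $L$, and apply the theorem to a suitable multiple of
$G(\bc_0+r\by/t)$. This shows that the box contains
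$O(1+|L/r|^{n-2})$ zeros of $G$ in each class modulo $r$. The lemma now
follows from (\ref{fullav}) and (\ref{transfer}), since
$|d||r|^n\le|b|^{n/2}|d|^{-1}$.

\bigskip

We are ready to estimate $E$. Let $U$ and $B$ run over $1,2,4,\dots$,
and consider the ranges $U\le\br{\theta}<2U$ and $B\le|b|<2B$. The first
of these has measure $O(U^{1+\ep})$, by (\ref{cover}). For the second we
fix $b_0$ with $|b_0|=B$, and use (\ref{units}) to choose each generator
$b$ in $b_0\mathcal T$. We put $Y=UB$ and $L=\tau b_0/P$, so that
\[|L|\asymp U^{1/2}B/T,\qquad|L\tau|\asymp Y/T.\]
Lemmas \ref{ldelta} and \ref{lint} then give
\begin{equation}\label{Esum}
E\ll\sum_{U,B}U^{\ep}(1+Y/|Q|)^{-A}E(U,B),
\end{equation}
where
\[E(U,B)=\sup_{U\le\br{\theta}<2U}UB^{(1-n)/2}
\sum_{B\le|b|<2B}\ \sum_{\bc\ne\bo}\la(b)\Psi_L(\bc).\]
The trivial bound $\la(b)\le|b|^{(n+1)/2}$, with (\ref{decay}) and
(\ref{lattice}), shows that $E(U,B)\ll Y^2(Y/T)^n$. At a cost
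$O(T^{-1})$ we may therefore restrict (\ref{Esum}) to the
$O((\log T)^2)$ pairs with
\[T^{1/2}<Y\le T^{3/2+\ep}.\]
In the same way we may discard all $\bc$ with $\br{\bc/(L\tau)}>T$. The
remaining vectors have $|G(\bc)|\le T^{O(1)}$.

We write $b=b_1b_2$ with coprime factors, $b_1$ being cube-free and
$b_2$ cube-full. We subdivide so that $B_i\le|b_i|<2B_i$, where
$B_1B_2\asymp B$. By Lemma \ref{lprime} we have
\begin{equation}\label{cubefree}
\la(b_1)\ll T^{\ep}|(b_1)_{\bc}|^{1/2}.
\end{equation}
There are $O(B_2^{1/3})$ values of $b_2$, so that Lemma \ref{lA} yields
\begin{align}
UB^{(1-n)/2}B_1\sum_{b_2}\sum_{\bc}\la(b_2)\Psi_L(\bc)
&\ll T^{\ep}\left(DB_2^{-1/6}
+U^{1-n/6}B_1^{(3-n)/2}B_2^{(8-n)/6}\right)\nonumber\\
&\ll T^{\ep}\left(DB_2^{-1/6}+B_1^{-1/2}Y^{-1/6}\right),\label{key}
\end{align}
with
\[D=U^{-1/2}(Y/|Q|)^{(n+3)/2}T^{(9-n)/4}\ll T^{\ep}U^{-1/2}.\]

Consider first the vectors with $G(\bc)=0$. For these (\ref{cubefree})
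gives $\sum_{b_1}\la(b_1)\ll T^{\ep}B_1^{3/2}$, so by (\ref{key}) their
contribution to $E(U,B)$ is
\[\ll T^{\ep}\left(U^{-1/2}B_1^{1/2}B_2^{-1/6}+Y^{-1/6}\right).\]
Alternatively we may use Lemma \ref{lB}. The sum of
$|d|^{-1}|b_2|^{-1/4-\ep}$ over all cube-full $b_2=r^2d$ converges, as
one sees from its Euler product, whence
$\sum_{|b_2|<2B_2}|d|^{-1}\ll B_2^{1/4+\ep}$. The contribution is
therefore also
\begin{align*}
&\ll T^{\ep}UB^{(1-n)/2}B_1^{3/2}
\left(B_2^{n/2+1/4}+B_2^{4/3}|L|^{n-2}\right)\\
&\ll T^{\ep}\left(UB_1^{2-n/2}B_2^{3/4}+Y^{n/2}T^{2-n}\right)
\ll T^{\ep}\left(UB_1^{-5/2}B_2^{3/4}+T^{-1/4}\right).
\end{align*}
Now
\[\left(U^{-1/2}B_1^{1/2}B_2^{-1/6}\right)^{33/40}
\left(UB_1^{-5/2}B_2^{3/4}\right)^{7/40}
=U^{-19/80}B_1^{-1/40}B_2^{-1/160},\]
which is $O(Y^{-1/160})$. Since $Y>T^{1/2}$, the vectors with
$G(\bc)=0$ contribute $O(T^{\ep-1/320})$ in all.

Suppose next that $G(\bc)\ne0$. Then $(b_1)_{\bc}$ divides $G(\bc)^2$,
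and so takes $O(T^{\ep})$ values. For any $R\ge1$ we deduce from
(\ref{cubefree}) that
\[\sum_{\substack{|b_1|<2B_1\\ |(b_1)_{\bc}|\ge R}}\la(b_1)
\ll T^{\ep}B_1R^{-1/2}.\]
By (\ref{key}) the terms with $G(\bc)\ne0$ and $|(b_1)_{\bc}|\ge R$
therefore contribute
\begin{equation}\label{generic}
\ll T^{\ep}\left(DR^{-1/2}B_2^{-1/6}+T^{-1/12}\right)
\end{equation}
to $E(U,B)$. If $n\ge10$ then $D\ll T^{\ep-1/4}$, and on taking $R=1$ we
find that $E\ll T^{-1/400}$. This proves the theorem for $n\ge10$.

Finally let $n=9$, so that
\[D=U^{-1/2}(Y/|Q|)^6=(B/|Q|)^{1/2}(Y/|Q|)^{11/2}.\]
If $B\le T^{5/4}$ then $D\ll T^{\ep-1/8}$, and (\ref{generic}) with
$R=1$ is again satisfactory. Suppose then that $B>T^{5/4}$. Any term
with $|b_{\bc}|>B^{1/20}$ has
$|(b_1)_{\bc}|\ge\max(1,B^{1/20}/(2B_2))$, so (\ref{generic}) shows that
such terms contribute $O(T^{\ep}B^{-1/120})=O(T^{\ep-1/96})$. For the
others we may use (\ref{transfer}) and Theorem \ref{th4}, since
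$|L|\gg B/T>B^{1/5}$. They contribute
\[\ll UB^{-4}|L|^9B(\log B)^{-5/54}\ll D(\log T)^{-5/54}.\]
Returning to (\ref{Esum}) we conclude that
\[E\ll T^{-1/400}+(\log T)^{-5/54}\sum_{U,Y}U^{\ep-1/2}
\frac{(Y/|Q|)^6}{(1+Y/|Q|)^{7}},\]
where $U$ and $Y$ run over powers of 2. The sum is $O(1)$, and Theorem
\ref{th3} is proved.

\section{Proof of Theorem \ref{th2}}

A continuous function $w$ of compact support on $\mathcal X$ extends to
one on $\Omega$, and may then be approximated uniformly by weights
supported in a fixed compact subset of $\Omega$. Thus Theorem \ref{th3}
holds for all such $w$, with the error term $o(|P|^{n-3})$.

We may assume that $f\ge0$, and we regard $f$ as a function on
$\mathcal X$ by means of the principal $K_S^*$-bundle
$\mathcal X\to X_S$. Put $\|\bx\|=\prod_{v\in S}\|\bx\|_v$, and let
$\phi$ be a continuous function of compact support on $(0,\infty)$. The
group $\fo^*$ acts freely and properly on $\mathcal X$. The function
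$f(\bx)\phi(\|\bx\|)$ is invariant under this action, and has compact
support modulo $\fo^*$, by (\ref{units}). It can therefore be written as
$\sum_{u\in\fo^*}w(u\bx)$ with $w$ continuous and of compact support.

Let $\mathcal R$ be a set of representatives for the non-zero zeros of
$C$ in $\fo^n$, modulo $\fo^*$. Choosing $P$ with $|P|=T$ we obtain
\[\sum_{\bx\in\mathcal R}f(\bx)\phi(\|\bx\|/T)
=\left(\fS\mu(w)+o(1)\right)T^{n-3}.\]
If we write a point of $\mathcal X$ as $t\bx$, with $\bx$ in one of the
charts used to define $\omega_S$, then
$d\mu=\|t\bx\|^{n-3}|t|^{-1}dt\,d\omega_S$. Since $\fo$ has class number
1 and covolume 1, the class number formula says that the image of
$dt/|t|$ on $K_S^*/\fo^*$ under $t\mapsto y=|t|$ is $\kappa\,dy/y$.
Hence
\[\mu(w)=\kappa\int_{X_S}f\,d\omega_S\int_0^{\infty}\phi(y)y^{n-4}dy.\]
We let $\phi$ approximate the characteristic function of $(\frac12,1]$
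from above and below, and sum over $T,T/2,T/4,\dots$, noting that
$\|\bx\|\ge1$ on $\mathcal R$. This gives
\[\sum_{\substack{\bx\in\mathcal R\\ \|\bx\|\le T}}f(\bx)=
\left(\frac{\kappa\fS}{n-3}\int_{X_S}f\,d\omega_S+o(1)\right)T^{n-3}.\]
By M\"obius inversion over the ideals of $\fo$, restricting to vectors
with coprime coordinates divides the leading constant by
$\zeta_{\fo}(n-3)$. These vectors correspond bijectively to the points
$x\in X(K)$, and they satisfy $H(x)=\|\bx\|^{n-3}$. Theorem \ref{th2}
follows on taking $Z=T^{n-3}$.

\end{document}
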